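# Finite Hilbert stability of smooth curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth curve of genus $g\ge2$, embedded by a complete linear system of degree $d$, has stable $m$-th Hilbert point whenever $(m-1)(d-2g)>g$. Every smooth bicanonical curve has stable $m$-th Hilbert point for all $m\ge2$, unless $(g,m)=(3,2)$. For all but finitely many pairs $(g,m)$ with $m\ge3$, we determine exactly which smooth canonical curves have stable $m$-th Hilbert point.

## 1. Introduction

We work over $\mathbb C$. Let $C$ be a smooth projective curve of genus $g\ge2$, let $L$ be a line bundle giving a projectively normal embedding, and let $V=H^0(L)$. For $m\ge2$, the *$m$-th Hilbert point* $[C]_m$ is the quotient $\operatorname{Sym}^mV\to H^0(L^m)$, viewed in a Grassmannian with its Plücker linearization. Stability refers to $\mathrm{SL}(V)$, and *unstable* means not semistable.

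Mumford and Gieseker proved that $[C]_m$ is stable for $m\gg0$ if $\deg L\ge2g+1$ or $L=\omega_C$ [Mu, Gi, Mo]. For which finite $m$ does this hold? Alper, Fedorchuk and Smyth call this "a basic open problem in GIT" [AFS, §1]. The canonical and bicanonical cases are the ones needed in the Hassett–Keel program.

### Previous results

Apart from low genus, for example [CJL], the best results I know concern general curves or special examples.

* Morrison and Swinarski verified stability by computer for certain curves of small genus with many automorphisms [MS].
* A *general* canonical or bicanonical curve is semistable for all $m\ge2$. A *general* bicanonical curve is stable for $m\ge3$ [AFS].
* Gieseker–Petri general canonical curves are semistable for $m=2$ [FJ].
* Canonical bielliptic curves are unstable for $m\le(g-3)/2$. A general one of odd genus is semistable for $m\ge(g-1)/2$ [AFS].
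* A general trigonal canonical curve of even genus is semistable for $m\ge2$. A heuristic suggests that all smooth trigonal curves are semistable for $m\ge3$ [AFS].

### New results

Our theorems apply to every smooth curve.

**Theorem A.** *Let $\deg L=d\ge2g+1$. If $(m-1)(d-2g)>g$, then $[C]_m$ is stable. If $C$ is hyperelliptic, $L$ is a multiple of the $g^1_2$, and $m(d-2g)\le g$, then $[C]_m$ is unstable.*

So for even $d$, the bound on $m$ is within one of the best possible.

**Corollary B.** *Let $L=\omega_C^\nu$ with $\nu\ge2$ and $(g,\nu)\ne(2,2)$. Then $[C]_m$ is stable for every $m\ge2$, unless $(g,\nu,m)=(3,2,2)$. In that case hyperelliptic curves are unstable.*

To my knowledge, the bicanonical statement was first conjectured by I. Morrison.

**Theorem C.** *Let $C$ be non-hyperelliptic, $L=\omega_C$, and $m\ge3$.*

1. *If $C$ is a double cover of a curve of genus $h$ with $g>(2m+1)h$, then $[C]_m$ is unstable.*
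2. *Otherwise $[C]_m$ is stable, provided $m\ge7$ or $g\ge360$.*

In particular, every smooth canonical curve is stable for $m\ge\max(7,(g-1)/2)$, and bielliptic curves show that $(g-1)/2$ cannot be lowered. We do not treat canonical curves for $m=2$. We also leave part 2 open for the finitely many pairs with $3\le m\le6$ and $g<360$.

### Method

Behrend and Noohi [BN, §3] treat stability as a property of the multiplication maps of a truncated graded algebra, with independent changes of basis in each degree. They test it on multiplicative filtrations with nonnegative weights. For a curve, their criterion is equivalent to the classical one. We adopt their nonnegative weights and, in a similar spirit to their independent changes of basis, weight each factor of a product separately. We work with products of subquotients of $V$, taken in subfields of $\mathbb C(C)$.

The proofs rest on three older tools:

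* Gieseker's chains of product spaces [Gi];
* the averaging of monomial bases, as in [AFS];
* Castelnuovo's general position argument, whose consequence (3) below is related to Freiman's theorem for function fields [CZ].

## 2. Weighted products

### 2.1. Dimensions

Let $K$ be the function field of a curve of genus $g\ge1$. We consider nonzero finite-dimensional $\mathbb C$-subspaces of $K$. Write $UW$ for the span of all products, and $U^m$ for the $m$-fold product. Call $U$ *birational* if the ratios of its elements generate $K$. Let $d(U)$ be the degree of the moving part of the corresponding linear system.

The kernel of $U\otimes W\to UW$ misses the Segre variety, so

$$\dim UW\ge\dim U+\dim W-1.\tag{1}$$

Let $U$ be birational of dimension $u$, let $s\in U$ be general, and let $\Gamma$ be the set of its $d(U)$ moving zeros. Write $r(W)$ for the rank of evaluation of $W$ on $\Gamma$.

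**Lemma 1.** *For spaces $W,W'$ fixed before choosing $s$, and $v=\dim W$,*

$$\begin{gathered}r(W)\ge\min(v,u-1),\qquad r(WW')\ge\min\big(d(U),\,r(W)+r(W')-1\big),\\ \dim UW\ge v+r(UW).\end{gathered}\tag{2}$$

*Consequently*

$$\dim UW\ge u+v-1+\min(g,\,v-1,\,u-2),\tag{3}$$

$$\dim U^m\ge1+\sum_{k=1}^m\min\big(d(U),\,k(u-2)+1\big).\tag{4}$$

*Proof.* The monodromy on $\Gamma$ is the full symmetric group [ACGH, III.1]. Hence subsets of $\Gamma$ of equal size impose equally many conditions on $W$. A general $\Gamma$ contains $u-1$ general points of the curve, which gives the first inequality.

Take at most $r(W)+r(W')-1$ points of $\Gamma$, and one point $p$ among them. Split the others into sets of sizes at most $r(W)-1$ and $r(W')-1$. Some product of an element of $W$ and an element of $W'$ vanishes on both sets but not at $p$. This gives the second inequality. The third holds because $sW$ vanishes on $\Gamma$.

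Riemann–Roch and Clifford's theorem give $d(U)\ge u-1+\min(g,u-1)$. Now (3) and (4) follow from (2). ∎

### 2.2. Weights

A *weighted space* is a space $V$ with a filtration $V^{\ge t}=\langle x_i:\lambda_i\ge t\rangle$, for a basis $x_1,\dots,x_n$ and weights $\lambda_1\ge\dots\ge\lambda_n\ge0$. Put $\lambda_{n+1}=0$ and

$$V_i=\langle x_1,\dots,x_i\rangle,\qquad\delta_i=\lambda_i-\lambda_{i+1},$$

$$w(V)=\sum\lambda_i=\sum i\delta_i=\int_0^\infty\dim V^{\ge t}\,dt.$$

Subspaces and quotients inherit filtrations, and $w$ is additive in short exact sequences. Products are filtered by $(UW)^{\ge t}=\sum_sU^{\ge s}W^{\ge t-s}$. Thus $w(V^m)$ is the largest total weight of a basis of $V^m$ consisting of monomials in the $x_i$.

View $V=H^0(L)$ inside $\mathbb C(C)$, and put

$$\rho=\frac{m\dim V^m}{n}.$$

The Hilbert–Mumford criterion [AFS, §2] says that $[C]_m$ is stable if and only if

$$w(V^m)>\rho\,w(V)\quad\text{for every weighting with }\lambda_1>\lambda_n=0.\tag{5}$$

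Semistability corresponds to the weak inequality. In [BN], (5) is the condition $F(m)>F(1)$ on the Futaki function.

Give weight $1$ to a subspace $V'\subset V$ and weight $0$ to a complement. Then $w(V^m)\le m\dim V^m-\dim(V^m/V'^m)$. Hence

$$\dim(V^m/V'^m)>\rho\dim(V/V')\quad\Longrightarrow\quad[C]_m\text{ is unstable}.\tag{6}$$

### 2.3. Paths

Let $U^{(1)},\dots,U^{(l)}\subset K$ be weighted spaces of dimensions $u_1,\dots,u_l$. A *path* is a sequence $I_0,I_1,\dots$ of multi-indices from $(1,\dots,1)$ to $(u_1,\dots,u_l)$, each step raising one coordinate by one. For $I=(i_k)$, put $U_I=\prod_kU^{(k)}_{i_k}$ and $\lambda_I=\sum_k\lambda^{(k)}_{i_k}$. Let $P$ be the full product.

**Lemma 2.**

(a) *Given a path, let $D_k(i)$ be $\dim U_I$ at its last point $I$ with $i_k=i$. Then $w(P)\ge\sum_{k,i}\delta^{(k)}_iD_k(i)$.*

(b) *We have $w(P)\ge\big(1+\sum_k(u_k-1)\big)\sum_kw(U^{(k)})/u_k$.*

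*Proof.* Since $U_I\subset P^{\ge\lambda_I}$,

$$w(P)\ge\sum_p(\dim U_{I_p}-\dim U_{I_{p-1}})\lambda_{I_p},$$

where $U_{I_{-1}}=0$. Summation by parts gives (a).

By (1), $\dim U_{I_p}\ge p+1$, so $w(P)\ge\sum_p\lambda_{I_p}$. Choose the path uniformly at random. The steps in direction $k$ cut the other steps into $u_k$ blocks with exchangeable lengths. So all values of the $k$-th coordinate occur equally often on average, which gives (b). ∎

### 2.4. Bounds and heads

Fix $m\ge2$ and a birational weighted space $V$ of dimension $n$. Call a function $N$ a *bound* if

$$w(V^m)\ge\sum_{i\le n}\delta_iN(i).$$

Convex combinations of bounds are bounds. To prove (5), it suffices to find a bound with $N(i)>\rho i$ for all $i<n$.

Let $V_j^\circ$ be $V_j$ with the weights $\lambda_i-\lambda_j$. Call $N$ a *head at $j$* if

$$w\big((V_j^\circ)^m\big)\ge\sum_{i<j}\delta_iN(i).$$

With $V_{n+1}=V$, define

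$$S(i)=\sum_{k=0}^{m-1}\dim V_i^{m-k}V_{i+1}^k\ \ge\ m\dim V_i^m.$$

**Lemma 3.** *A head at $j$, extended by $N(i)=S(i)$ for $i\ge j$, is a bound.*

*Proof.* The weight of a monomial basis is $\sum_i\delta_ic_i$, where $c_i$ counts all occurrences of $x_1,\dots,x_i$ in it. Take a monomial basis of $V_j^m$ of largest weight, and extend it along the chain of spaces $V_i^{m-k}V_{i+1}^k$ with $i\ge j$. For such $i$, at least $\dim V_i^{m-k}V_{i+1}^k$ basis elements have $m-k$ or more factors of index $\le i$. Summing over $k$ gives $c_i\ge S(i)$. ∎

From now on, **$b$ is the largest index for which $V_b$ is not birational**. Since $g\ge1$, we have $2\le b<n$. Dividing by $x_1$, we assume $x_1=1$. Let $F$ be the field generated by $V_b$, and put $x=x_{b+1}$. Then $F\ne K=F(x)$.

## 3. The basic estimate

The sum $V_b^m+xV_b^{m-1}$ is direct. The next lemma shows that, up to index $g+1$, every flag does as well as if it had such a decomposition. Put

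$$\sigma_m(a)=m^2+(m-1)^2\,\frac{a-2}{a}.$$

**Lemma 4.** *Let $b\le a<n$, and suppose that $a=b$ or $a\le g+1$. Then $N(i)=\sigma_m(a)\,i$ is a head at $a+1$.*

*Proof.* We may assume $\lambda_{a+1}=0$. We use two paths in $\{1,\dots,a\}^l$:

* the *diagonal path*, with points $(i+1,\dots,i+1,i,\dots,i)$;
* the *edge path*, with points $(a,\dots,a,i,1,\dots,1)$.

For $i<a$, the total numbers of entries $\le i$ along these paths are $l^2i-\binom l2$ and $li+(a-1)\binom l2$. Average them with coefficients $(a-1)/a$ and $1/a$. The result is $l(l(a-1)+1)\,i/a$, which is also correct for $i=a$. The values for $l=m$ and $l=m-1$ add up to $\sigma_m(a)i$.

Let $(I_p)$ and $(J_q)$ be the paths of the same type for $l=m$ and $l=m-1$. It suffices to prove

$$\dim(V_{a+1}^m)^{\ge t}\ \ge\ \#\{p:\lambda_{I_p}\ge t\}+\#\{q:\lambda_{J_q}\ge t\},\tag{7}$$

since integrating and averaging then gives the lemma. If one of the two sets is empty, (7) follows from (1). Otherwise it follows from the claim that, for all $p$ and $q$,

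$$\dim\big(V_{I_p}+V_{J_q}V_{a+1}\big)\ge p+q+2.\tag{8}$$

If all entries of $I_p$ and $J_q$ are at most $b$, then $V_{I_p}+xV_{J_q}$ is a direct sum, and (8) follows from (1). So assume some entry exceeds $b$. Then $3\le a\le g+1$.

By (3), multiplying a birational space of dimension greater than $i$ by $V_i$, where $i\le a$, raises the dimension by at least $2(i-1)$. Therefore

$$\dim V_{J_q}V_{a+1}\ge a+1+2q.\tag{9}$$

This proves (8) when $p<q+a$.

Suppose $p\ge q+a$, and let $c$ be the largest entry of $I_p$. All entries of $J_q$ are at most $c$. Indeed, on the edge path $c=a$, and on the diagonal path $q\le m(c-1)-a\le(m-1)(c-1)$. Hence $c>b$, and $V_c$ is birational.

Multiply $V_c$ successively by the other factors of $V_{I_p}$. Each factor $V_i$ adds at least $2(i-1)$ to the dimension, except for a possible loss of one when $i=c$ and the current dimension is $c$. If some entry lies strictly between $1$ and $c$, we avoid this loss by using that factor first. Thus

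$$\dim V_{I_p}\ge2p+2-c-\epsilon=(p+q+2)+(p-q-a)+(a-c)-\epsilon,$$

where $\epsilon=1$ if all entries lie in $\{1,c\}$, and $\epsilon=0$ otherwise.

Only one case remains: $p=q+a$ and $V_{I_p}=V_a^k$ with $k\ge2$. For either type of path we then have $V_{J_q}=V_a^{k-2}V_{a-1}$ and $V_{J_{q+1}}=V_a^{k-1}$. So

$$V_{J_{q+1}}V_{a+1}=V_{I_p}+V_{J_q}V_{a+1}+\mathbb C\,x_a^{k-1}x_{a+1}.$$

By (9), the left side has dimension at least $a+3+2q=p+q+3$. This proves (8). ∎

**Proposition 5.** *Let $1\le\gamma\le\min(g,n-2)$ and $a=\max(b,\gamma+1)$. Then*

$$N(i)=\begin{cases}\sigma_m(a)\,i,&i\le a,\\ m^2i+m(m-1)(\gamma-1),&i>a\end{cases}$$

*is a bound, and $\sigma_m(a)\ge m^2+(m-1)^2\frac{\gamma-1}{\gamma+1}$.*

*Proof.* For $i>a$, repeated use of (3) gives

$$\dim V_i^m\ge m(i-1)+1+(m-1)\gamma.\tag{10}$$

Apply Lemmas 3 and 4, and note that $\sigma_m$ is strictly increasing. ∎

## 4. Nonspecial embeddings

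### Proof of Theorem A

Here $n=d-g+1$ and $\rho=m^2+m(m-1)(g-1)/n$. Apply Proposition 5 with $\gamma=g$. For $a<i<n$ it gives $N(i)>\rho i$. Moreover

$$\sigma_m(g+1)\ge\rho\iff(m-1)n\ge m(g+1)\iff(m-1)(d-2g)\ge g+1.$$

So the weak form of (5) holds. It is strict unless all three of the following hold:

$$(m-1)(d-2g)=g+1,\qquad a=g+1,\qquad\lambda_{a+1}=0.$$

In that case, let $e\le g+1$ be the last index with $\lambda_e>0$. We have $\dim V^{m-1}=2(m-1)g+2$. For small $t>0$, (3) gives

$$\dim(V^m)^{\ge t}=\dim V_eV^{m-1}\ge2(m-1)g+2e.$$

For the diagonal paths and small $t$, the right side of (7) equals $(2m-1)e$ if $e\le g$, and $(2m-1)g+2$ if $e=g+1$. Both are smaller than $2(m-1)g+2e$. So the estimate of $w(V^m)$ by the diagonal paths is strict, and (5) follows.

For the second statement, let $L$ be $e$ times the $g^1_2$, and let $V'=\operatorname{Sym}^eH^0(g^1_2)$. Put $t=d-2g$, so that $\dim V/V'=t/2$. If $g\ge mt$, then

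$$\dim V^m/V'^m=(m-1)g+mt/2\ge m(2m-1)t/2>\rho t/2.$$

Now apply (6). ∎

### Proof of Corollary B

Theorem A covers all triples $(g,\nu,m)$ except $(3,2,2)$, $(4,2,2)$ and $(2,3,2)$. In the first case, for a hyperelliptic curve, the subspace $V'$ above satisfies (6), because $5>14/3$.

For the other two cases we need further heads. Let $m=2$ and $\max(b,g+1)\le a<n$. Apply Lemma 1 to $U=V_{a+1}^\circ$, which has $d(U)\ge a+g$. The kernel of evaluation of $U^2$ on $\Gamma$ contains $sV_a$, so it has weight at least $w(U)$. Also

$$r(V_iV_j)\ge\min(a+g,\,i+j-1)\qquad(i,j\le a).$$

So the weight of the image is at least the sum of $\lambda_{I_p}$ over the first $a+g$ points of any path in $\{1,\dots,a\}^2$.

Averaging as in Lemma 4, we obtain the head $(5-2/a)i-e(i)$ at $a+1$. Here $e(i)$ is the averaged number of entries $\le i$ in the last $a-g-1$ points of the two paths. By (3), we can extend this head by $S(i)\ge4i-1+2g$ for $a<i<n$.

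**The case $(4,2,2)$.** Here $n=9$ and $\rho=14/3$. We get the following bounds, each valid when $b\le a$.

| $a$ | $N(i)/i$ for $i\le5$ | $N(6)$ | $N(7)$ | $N(8)$ |
|---|---|---|---|---|
| 5 | 23/5 | 31 | 35 | 39 |
| 6 | 14/3 | 26 | 35 | 39 |
| 7 | 33/7 | 27 | 29 | 39 |
| 8 | 19/4 | 227/8 | 30 | 32 |

We must exceed $(14/3,\,28,\,98/3,\,112/3)$.

* If $b\le5$, combine the rows with coefficients $0.3,\,0.3,\,0.2,\,0.2$. The result is $(4.672\ldots,\,28.175,\,32.8,\,37.6)$.
* If $b=6$, Lemma 4 gives the row $(14/3,28,35,39)$. Take $4/5$ of it and $1/5$ of the last row.
* If $b\ge7$, then $\sigma_2(b)>\rho$, and Proposition 5 suffices.

**The case $(2,3,2)$.** Here $n=5$ and $\rho=22/5$. If $b=4$, then $\sigma_2(b)>\rho$. Suppose $b\le3$. The bounds for $a=3$ and $a=4$ have slopes $13/3$ and $9/2$ on $i\le3$, and values $19$ and $16$ at $i=4$. The coefficients $4/7$ and $3/7$ give slope $185/42>\rho$ and $N(4)=124/7>4\rho$. ∎

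## 5. Canonical curves

Now $n=g$, and $\dim V^m=(2m-1)(g-1)$ by Noether's theorem. Put

$$A=m(2m-1)=(2m+1)(m-1)+1,\qquad\text{so that}\qquad\rho=A-A/g.$$

### 5.1. Proof of Theorem C(1)

Let $\pi$ be the double cover. Then $\omega_C=\pi^*M$ with $\deg M=g-1$. The subspace $V'=H^0(M)$ has codimension $h$. Since $V'^m\subset H^0(M^m)$,

$$\dim V^m/V'^m\ge(m-1)(g-1)+h-1.$$

As $h\le(g-1)/(2m+1)$ and $m\ge3$,

$$(\rho-1)h\le(m-1)(g-1)-\frac{A}{2m+1}\cdot\frac{g-1}{g}<(m-1)(g-1)-1.$$

So (6) applies. This extends the bielliptic computation in [AFS]. ∎

The rest of the paper proves Theorem C(2). If $g=3$, the Hilbert–Mumford index of $[C]_m$ for $m\ge4$ is a positive multiple of that of the quartic equation, and smooth plane quartics are stable. So assume $g\ge4$. Fix a weighting as in (5), and put $\kappa=[K:F]$.

### 5.2. The birational part of the flag

**Lemma 6.** *Let $b<i<g$.*

(i) $S(i)\ge Ai-\binom{m+1}2-3$.

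(ii) *$S(i)>\rho i$ if $i\ge9$, or if $i\ge5$ and $m\ge7$.*

(iii) *$S(i)\ge Ai+m\big((m-2)i-5m+7\big)$ if $g\ge3i-6$.*

*Proof.* Put $d_i=d(V_i)$. Clifford's theorem for a non-hyperelliptic curve gives $d_i\ge2i-1$.

By (3), $\dim V_i^2\ge3i-3$ and $\dim V_iV_{i+1}\ge3i-1$, and each further factor $V_{i+1}$ adds at least $2i$. Multiply by the remaining factors $V_i$ last. By (2), each adds at least $2i-1$, with one exception: if $i=3$ and it is the third factor, it adds at least $2i-2$.

For $i\ge4$, the term $k=0$ of $S(i)$ is therefore at least $(2m-1)i-m-1$. Each term with $k\ge1$ is at least $(2m-1)i-m+k$. Summing,

$$S(i)\ge Ai-\tbinom{m+1}2-1\qquad(i\ge4).\tag{11}$$

For $i=3$, only the terms $k=0,1$ can be smaller, each by one. This proves (i).

Castelnuovo's bound [ACGH, III.2] states that

$$g\le\sum_{k\ge1}\max\big(0,\,d_i-k(i-2)-1\big).$$

If $d_i\le3i-5$, the right side equals $2d_i-3i+4$. Hence

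$$d_i\ge\min\big(3i-4,\ (g+3i-4)/2\big).$$

If $g\ge3i-6$, the terms with $k\ge3$ in (4), applied to $V_i$, are thus at least $3i-5$. This gives (iii).

For $i\ge g/2$, part (ii) follows from (11), since $A/2>\binom{m+1}2+1$. For $i<g/2$, we have $d_i\ge\min(3i-4,(5i-3)/2)$.

* If $i\ge9$, the terms with $k\ge3$ in (4) are at least $2i+3$.
* If $i\ge5$, the term $k=3$ is at least $2i$, and later terms are at least $2i+1$.

Under either hypothesis of (ii), we get $\dim V_i^m\ge(2m-1)i$. Hence $S(i)\ge Ai>\rho i$. ∎

### 5.3. Double covers

Call $j>b$ *good* if $w((V_j^\circ)^m)\ge\rho'w(V_j^\circ)$ for some $\rho'>\rho$. Then $N(i)=\rho'i$ is a head at $j$.

**Proposition 7.** *Let $\kappa=2$. If $b\ge5$, or if $b=4$ and $m\ge4$, there is a good $j$.*

*Proof.* Let $h\ge1$ be the genus of $F$. By hypothesis, $g\le(2m+1)h$. Put

$$B=m^2+(m-1)^2=A-(m-1),\qquad\rho'=B+(m-1)\frac{h-1}h.$$

Since $A/g>(m-1)/h$, we have $\rho<\rho'\le A$.

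For $j>b$, let $V'=V_j^\circ\cap F$ and $U=V_j^\circ/V'$, of dimensions $a$ and $u$. Identify $K/F$ with $F$ as an $F$-vector space, so that $U\subset F$. Put $W=V'^{m-1}$. Intersecting with $F$ and projecting to $K/F$ gives

$$w\big((V_j^\circ)^m\big)\ge w(V'^m)+w(WU),\qquad w(V_j^\circ)=w(V')+w(U).\tag{12}$$

Primes will denote the data attached to $V'$, which is a birational subspace of $F$.

**Step 1: an estimate on the quotient curve.** Put $\gamma=\min(h,a-2)$ and $c=\max(b',\gamma+1)$. Proposition 5, applied in degrees $m$ and $m-1$, gives

$$w(V'^m)+w(W)\ge\sum_i\delta_i'N'(i),$$

where

$$N'(i)=\begin{cases}Bi+\big((m-1)^2+(m-2)^2\big)\frac{\gamma-1}{\gamma+1}\,i,&i\le c,\\ Bi+2(m-1)^2(\gamma-1),&i>c.\end{cases}$$

We compare $N'(i)$ with $\rho'i$.

* If $h=1$, they are equal.
* Suppose $\gamma=a-2<h$. Then either $\gamma\ge3$, or $\gamma=2$ and $m\ge4$. In both cases $N'(i)\ge Ai$ for $i\le c$. The only other index is $i=a$, and there $N'(a)\ge Aa$ because $2(m-1)(a-3)\ge a$.
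* Suppose $\gamma=h\ge2$. Then $N'(i)\ge\rho'i$ for $i\le c$, because $(m-1)^2+(m-2)^2\ge\frac32(m-1)$. For $i>c$, it holds whenever $i\le2(m-1)h$.

So $j=b+1$, for which $a=b$ and $w(U)=0$, is good unless $h\ge2$ and $b>2(m-1)h$. Assume this from now on. Then $\gamma=h$.

**Step 2: the choice of $j$.** On the quotient curve, $V\cap F$ has degree at most $g-1$ and dimension greater than $h$. It is therefore nonspecial, and

$$\dim(V\cap F)\le g-h\le2mh.$$

The same degree bound gives $2(b'-1)\le g-1$. Hence $c\le2(m-1)h$.

Put $\varepsilon_i=2mh-i$, which is nonnegative for $i\le a$. Choose the least $j>b$ for which

$$h-u\le\varepsilon_a/4.\tag{13}$$

It exists, because $u\ge h$ when $j=g$.

Increasing $a$ cannot make (13) become true, so the last step increased $u$. Therefore the smallest weight of $U$ is zero. Minimality also gives $u\le h$, and $\varepsilon_a+1\le4(h-u+1)$ if $u\ge2$.

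For $c<i\le a$, (10) gives

$$\dim(V_i')^{m-1}\ge t_i:=(A-2)h-(m-1)(\varepsilon_i+1)+1.$$

If a member $W_t$ of the flag of $W$ contains $(V_i')^{m-1}$, then (3) gives

$$\dim W_tU_v\ge t+2(v-1)\ge t_i+2(v-1)\qquad(v\le u).\tag{14}$$

**Step 3: a path for $WU$.** Start at $(t,v)=(1,1)$. Raise $v$ if $v<u$ and $\dim W_tU_v\ge Av$. Otherwise raise $t$.

This path reaches $(\dim W,u)$. Indeed, for $v<u$ we have $\varepsilon_a+1\le4(h-v)$, so (14) with $i=a$ gives

$$\dim WU_v\ge Av+(A-4m+2)(h-v)-1\ge Av.$$

Apply Lemma 2(a) to this path. We have $D_2(v)\ge Av$ for $v<u$, and the smallest weight of $U$ is zero. So the factor $U$ contributes at least $A\,w(U)$. The factor $W$ contributes

$$\int_0^\infty D_1(\dim W^{\ge\tau})\,d\tau,$$

where $D_1(0)=0$ and $D_1(t)\ge t$.

Let $c<i\le a$ and $(m-1)\lambda'_{i+1}<\tau\le(m-1)\lambda'_i$. Put $t=\dim W^{\ge\tau}$, so that $W_t\supset(V_i')^{m-1}$. Let $(t,v)$ be the last point of the path with first coordinate $t$. We claim that

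$$h-v\le\varepsilon_i/4.$$

If $v=u$, this follows from (13). If $v<u$, then $\dim W_tU_v<Av$, and (14) gives $(A-2)(h-v)\le(m-1)(\varepsilon_i+1)$. Since $A-2\ge5(m-1)$ and $h-v\ge1$, the claim follows.

By (14) again, $D_1(t)\ge t+2(h-1)-\varepsilon_i/2$. The interval of $\tau$ has length $(m-1)\delta_i'$. So, in estimating $w(V'^m)+w(WU)$, we may replace $N'(i)$ for $i>2(m-1)h$ by

$$N'(i)+(m-1)\big(2(h-1)-\varepsilon_i/2\big)=Bi+(m-1)\big(2m(h-1)-\varepsilon_i/2\big).$$

This is at least $\rho'i$, because $i=2mh-\varepsilon_i$ and $(h-1)/h\ge1/2$. Therefore

$$w(V'^m)+w(WU)\ge\rho'w(V')+A\,w(U),$$

and $j$ is good by (12). ∎

### 5.4. Covers of higher degree

If $\kappa\ge3$, the sum $V_b^m+xV_b^{m-1}+x^2V_b^{m-2}$ is direct. Lemma 2(b) gives the head $N(i)=\theta i$ at $b+1$, where

$$\theta=\frac1b\sum_{l=m-2}^ml\big(l(b-1)+1\big)=A+(m^2-5m+5)-\frac{3m^2-9m+8}b.\tag{15}$$

**Proposition 8.** *If $\kappa\ge3$, $3\le m\le6$ and $b\ge29$, there is a good $j$.*

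*Proof.* For $m=4,5,6$, formula (15) gives $\theta\ge A$, so $j=b+1$ is good.

Let $m=3$, so that $A=15$. For $j>b$, put

$$V'=V_j^\circ\cap F,\qquad U=\big(V_j^\circ\cap(F+Fx)\big)/V'.$$

Let $a\ge29$ and $u\ge1$ be their dimensions, and put $z=a+12-4u$.

Choose the least $j>b$ such that $z\le0$ or $V_j\not\subset F+Fx$. Such a $j$ exists. Indeed, $a\le(2g-2)/3+1$, and if $V\subset F+Fx$, then at $j=g$ we have $z=5a+12-4g\le0$, since $g\ge30$. In either case, $j>b+1$ and $w(V_j^\circ)=w(V')+w(U)$.

Say that a pair $(\alpha,\beta)$ is *attained* if

$$w\big((V_j^\circ)^3\big)\ge(15+\alpha/a)\,w(V')+(15+\beta/u)\,w(U).$$

Attained pairs form a convex set. We need one with $\alpha,\beta\ge0$.

Filter $K$ by $F\subset F+Fx\subset K$, and identify $U$ with a subspace of $F$ by taking coefficients of $x$. The three graded pieces of $V_j^3$ contain $V'^3$, $xV'^2U$ and $x^2V'U^2$. Lemma 2(b) applies to these with leading factors $3a-2$, $2a+u-2$ and $a+2u-2$. It shows that

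$$P_1=(4u-a-12,\ 4a-10u-6)=\big(-z,\ \tfrac32a-36+\tfrac52z\big)$$

is attained. If $z\le0$, then $z\ge-3$ by minimality, and both entries of $P_1$ are nonnegative.

If $z>0$, then $x_j\notin F+Fx$. Using $x_jV'^2$ in the third graded piece shows that

$$P_2=(2a+2u-12,\ 2a-14u-2)=\big(e,\ \tfrac72z-\tfrac32a-44\big)$$

is attained, where $e=2a+2u-12\ge2a-10$. The first entry of $eP_1+zP_2$ is zero. The second is at least

$$z\big(\tfrac52e-\tfrac32a-44\big)\ge z\big(\tfrac72a-69\big)>0.$$

Dividing by $e+z$ gives the required pair. ∎

### 5.5. Proof of Theorem C(2)

Propositions 7 and 8, with Lemmas 3 and 6(ii), prove (5) in the following two situations:

* $m\ge7$, $\kappa=2$ and $b\ge4$;
* $3\le m\le6$ and $b\ge29$.

For the remaining flags we use one more bound. Let $b<j\le g$. Lemma 2(a), applied to the edge path, gives the head

$$E_j(i)=\sum_{k=0}^{m-1}\dim V_iV_j^k$$

at $j$. By (3), $\dim V_j^k\ge(2k-1)(j-1)$ for $k\ge2$. Also by (3), $\dim V_iV_j^k\ge\dim V_j^k+2(i-1)$ for $k\ge1$ and $i<j$. Hence

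$$E_j(i)\ge(m-1)^2(j-1)+(2m-1)(i-1)+2.\tag{16}$$

**The remaining flags for $m\ge7$.** It suffices to find a bound $N$ with

$$N(i)\ge Ai-(m-1)^2\qquad(i<g).\tag{17}$$

Indeed, (16) then shows that the bound $\frac{g-1}gN+\frac1gE_g$ exceeds $\rho i$ for all $i<g$.

By Lemma 6(i), $S(i)$ satisfies (17) for $i>b$. So we only need a head at $b+1$ satisfying (17). There are three cases.

*Case 1: $\kappa=2$ and $b\le3$.* Since $C$ is not hyperelliptic, $F$ has positive genus and $b=3$. Apply Proposition 5 in $F$ with $\gamma=1$, in degrees $m$ and $m-1$. By (12), $(A-m+1)i$ is a head. It satisfies (17), because $3(m-1)\le(m-1)^2$.

*Case 2: $\kappa\ge3$ and $b\ge3$.* By (15), $(A-\theta)b\le6m-7\le(m-1)^2$. So the head $\theta i$ satisfies (17).

*Case 3: $\kappa\ge3$ and $b=2$.* The monomials of degree $m$ in $x_1,x_2,x_3$ with $x_3$-degree at most $2$ are independent. Extend them to a basis of $V_3^m$ along the chain $V_2^{m-k}V_3^k$. Counting occurrences of the variables gives a head with

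$$N(1)=\tfrac12(3m^2-3m+2),\qquad N(2)=S(2).$$

The first two terms of $S(2)$ are $m+1$ and $2m+1$. For $2\le k<m$, the space $V_2^{m-k}V_3^2$ has dimension $3(m-k+2)$. Since $d(V_3)\ge5$, each further factor $V_3$ adds at least $5$, by (2). So the $k$-th term is at least $3m+2(k-2)$, and $S(2)\ge4m^2-8m+8$. Thus

$$A-N(1)=\tfrac12(m-1)(m+2),\qquad2A-N(2)\le6m-8.$$

Both are at most $(m-1)^2$ for $m\ge7$.

**The remaining flags for $3\le m\le6$ and $g\ge360$.** Here $b\le28$. Let $N_1$ be the bound extending the head $\sigma_m(b)i$ of Lemma 4. Let $N_2$ be the bound extending $E_{121}$. Put $N=(3N_1+N_2)/4$.

For $121\le i<g$, Lemma 6(ii) gives $N(i)=S(i)>\rho i$. For $i\le120$, (16) gives

$$N_2(i)-Ai\ge(m-1)\big(120m-122-(2m-1)i\big).$$

If $i\le b$, then $N_1(i)-Ai\ge-(m-1)(i+2m-2)$. Since $i\le28$,

$$4\big(N(i)-Ai\big)\ge(m-1)(58m-172)>0.$$

If $b<i\le120$, Lemma 6(iii) gives

$$4\big(N(i)-Ai\big)\ge3m\big((m-2)i-5m+7\big)+(m-1)\big(120m-122-(2m-1)i\big).$$

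The right side is linear in $i$. It equals $105m^2-221m+122$ at $i=0$, and $225m^2-581m+2$ at $i=120$. Both values are positive for $m\ge3$.

Thus $N(i)>\rho i$ for all $i<g$. This proves (5) and completes the proof of Theorem C. ∎
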